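\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\o{\omega}
\def\p{\partial}
\def\one{\mathbf 1}
\def\mc{\mathcal}
\def\ms{\mathscr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Global continua of steady vortex rings and vortex pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1973 Norbury computed a family of steady vortex rings leading from Hill's spherical vortex to rings of small cross-section. Amick and Turner proved in 1988 that an unbounded continuum of rings emanates from Hill's vortex, but left open where it goes. We show that the flux constant takes every non-negative value on this continuum, and that the continuum ends in single thin rings of asymptotically circular cross-section which obey Kelvin's speed law. We also prove the planar counterpart suggested by Pierrehumbert's computations: a connected set of translating pairs of simply connected vortex patches joins a touching (Sadovskii) pair to the limit of two point vortices. The continua are obtained as limits of continua of regularized problems. The main new ingredient is a set of a priori estimates valid for all Steiner symmetric solutions.
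\end{abstract}

\subjclass[2020]{76B47, 35R35, 35B45, 35B32}
\keywords{Vortex rings. Hill's vortex. Sadovskii vortex. Global continua. A priori bounds}

\maketitle

\section{Introduction}

\noindent Let $\Pi=\{x=(z,r)\in\R^2: r>0\}$ and $m\in\{0,1\}$. The subject of this paper is the free boundary problem
\begin{equation}\label{1.1}
\left\{\begin{array}{l}
-\psi_{zz}-\psi_{rr}+\dfrac mr\,\psi_r=r^{2m}\,\one_A\quad\hbox{in }\Pi,\\[1.5ex]
A=\Big\{x\in\Pi:\ \psi(x)>\dfrac{W}{m+1}\,r^{m+1}+k\Big\},\\[1.5ex]
\psi=0\ \hbox{ on } r=0,\qquad \psi\to0\ \hbox{ as }|x|\to\infty,
\end{array}\right.
\end{equation}
where $W>0$ and $k\ge0$. For $m=1$, $\psi$ is the Stokes stream function of a vortex ring in an ideal fluid, with vorticity $r\one_A$, moving along the $z$-axis with speed $W$. For $m=0$, the odd extension of $\psi$ describes a planar pair of opposite vortex patches moving with speed $W$. The set $A$ is the \emph{core}, $k$ is the \emph{flux constant}, and $\Gamma=\int_Ar^m\,dz\,dr$ is the circulation.

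A set is called \emph{symmetric} if it has the form $\{(z,r)\in\Pi:|z|<h(r)\}$ for some function $h\ge0$. By a solution of \eqref{1.1} we mean a weak solution whose core is non-empty, bounded and symmetric. It belongs to the energy space $H$, the completion of $C_c^\infty(\Pi)$ in the norm $(\int_\Pi r^{-m}|\nabla\psi|^2)^{1/2}$. A dilation reduces any solution to one with $W=1$, and we set
$$
\ms S:=\{(k,\psi)\in[0,\infty)\times H:\ \psi\hbox{ is a solution of \eqref{1.1} with }W=1\}.
$$

Two kinds of rings are classical. For $k=0$ there is Hill's spherical vortex, which is unique \cite{AF86} and lies on a local branch \cite{No72,AF88}. At the other extreme are the thin rings of Helmholtz and Kelvin, constructed rigorously by Fraenkel \cite{Fr}. Norbury \cite{No73} found numerically a one-parameter family joining the two, which has become a standard model of a vortex ring. Amick and Turner \cite{AT} proved that Hill's vortex lies on a connected set of solutions which is unbounded in $[0,\infty)\times H$. Their theorem does not say whether $k$ is unbounded on this set, or whether the set contains any thin ring.

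Our first goal is to prove that the connection observed by Norbury exists. The second is to do the same for $m=0$. There the computations of Pierrehumbert \cite{Pi} indicate a family leading from two point vortices to a pair of patches in contact along a segment, known as a Sadovskii pair \cite{Sa,ST}. We obtain the following description of $\ms S$.
\begin{itemize}
\item The part of $\ms S$ over any interval $0\le k\le K$ is compact.
\item $\ms S$ has a connected component $\ms C$ on which $k$ takes every value in $[0,\infty)$.
\item A solution with $k=0$ is Hill's vortex if $m=1$ (this is \cite{AF86}), and a Sadovskii pair if $m=0$.
\item The core of \emph{every} solution with large $k$ is a single, nearly circular disc, whose radius $a$ is small compared with its distance $R$ from the axis. As $k\to\infty$,
\begin{equation}\label{1.2}
W=\frac{\Gamma}{4\pi R}\Big(\log\frac{8R}{a}-\frac14+o(1)\Big)\ \hbox{ if }m=1,\qquad
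W=\frac{\Gamma}{4\pi R}\,(1+o(1))\ \hbox{ if }m=0.
\end{equation}
\item If $m=0$ and $k>0$, every core is bounded by one $C^1$ Jordan curve, which carries no stagnation point.
\end{itemize}

The construction of $\ms C$ follows the scheme that L\'opez-G\'omez, Rabinowitz and Zanolin \cite{LRZ} used for $-\Delta u=\lambda u-a(x)u^p$ with $0<p<1$. They replace $u^p$ by $u(\e+u)^{p-1}$, find a continuum for each $\e>0$, prove bounds independent of $\e$, and pass to the limit by point set topology. The resulting component covers a whole half-line of parameters, even though its members may degenerate. The nonlinearity in \eqref{1.1} is the power $p=0$, and we regularize it in the same way. The benefit is that the shape of $\p A$ need not be controlled along the continuum. Limits of continua were already used in \cite{AT}. What was missing for \eqref{1.1} are the bounds, and their proof is the main contribution of this paper.

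We next recall some related work. Variational methods give individual rings for large ranges of the parameters \cite{FB,Ni,FT,AS}, but they do not connect these rings to one another. The asymptotic analysis of \cite{FT} concerns energy maximizers, and the uniqueness theorem of \cite{CLQZZ} concerns rings that are assumed to be concentrated. Neither property is known in advance on a continuum. For $m=0$, Garc\'ia and Haziot \cite{GH} continued the small pairs of Hmidi and Mateu \cite{HM} to a global curve. Their result ends in alternative kinds of degeneration and does not produce a touching pair. Sadovskii pairs were constructed by Choi, Jeong and Sim \cite{CJS} and by Huang and Tong \cite{HT}. We know of no earlier proof that one of them is connected to the small pairs.

Section 2 contains the a priori bounds and the construction of $\ms C$. Section 3 describes the solutions, and Section 4 lists the questions that remain.

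\section{The existence of a global continuum for \eqref{1.1}}

\noindent Let $\mc P_k(k,\psi)=k$. The main result of this section is the following.

\begin{theorem}\label{th2.1}
Let $m\in\{0,1\}$.
\begin{enumerate}
\item[(a)] For every $K\ge0$ the set $\ms S\cap\{k\le K\}$ is compact, and the corresponding cores lie in a fixed bounded set.
\item[(b)] $\ms S$ has a component $\ms C$ such that $\mc P_k(\ms C)=[0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (a), $k$ is unbounded on every unbounded subset of $\ms S$. This applies in particular to the continuum of \cite{AT}.
\end{remark}

We first fix the notation. The letters $C,c$ denote positive constants that may change from line to line. Put
\begin{gather*}
\o=\frac W{m+1},\qquad q(r)=\o r^{m+1}+k,\qquad \Psi=\psi-q,\qquad d\nu=r^m\,dz\,dr,\\
w=r^{-m/2}\psi,\qquad Q=r^{-m/2}q,\qquad \phi=w-Q,\qquad d\mu=r^{3m/2}\,dz\,dr .
\end{gather*}
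Thus $w\,d\mu=\psi\,d\nu$ and $\phi\,d\mu=\Psi\,d\nu$. A \emph{density} is a measurable function $\zeta:\Pi\to[0,1]$ with bounded support which is even in $z$ and non-increasing in $|z|$. We write $\psi=\mc G\zeta$ for the solution of the linear problem in \eqref{1.1} with $\zeta$ in place of $\one_A$.

Two classical representations of $\mc G$ will be used. For the first (see \cite{Ni,AF86,Bu}), let $n=m+4$ and write $r=|y|$ with $(z,y)\in\R\times\R^{m+3}=\R^n$. If $N$ is the Newtonian kernel of $\R^n$, then
\begin{equation}\label{v}
v:=r^{-m-1}\psi=N*\sigma,\qquad \sigma:=|y|^{m-1}\zeta .
\end{equation}
The function $|y|^{m-1}$ is uniformly locally in $L^{11/4}$, and $11/4>n/2$. Hence $v$ is continuous. Moreover, if densities supported in a fixed bounded set converge weakly$^*$, then the functions $v$ converge uniformly and the functions $\psi$ converge in $H$.

Integrating \eqref{v} over the angular variables gives the second representation,
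\begin{equation}\label{w}
\begin{gathered}
w(x)=\int_\Pi g(s)\,\zeta(x')\,d\mu(x'),\qquad s=\frac{|x-x'|^2}{rr'},\\
g(s)=\frac1{2\pi}\int_0^\pi\frac{\sin^{m+1}\vartheta\,d\vartheta}{(s+2-2\cos\vartheta)^{1+m/2}} .
\end{gathered}
\end{equation}
Let $\gamma(s)=-sg'(s)$. The formula for $g$ shows that
\begin{equation}\label{g1}
0<g\le g_0:=\frac1{4\pi}\log\Big(1+\frac4s\Big),\qquad 0<\gamma\le C\min\{1,g\},
\end{equation}
with $g=g_0$ if $m=0$. As $s\to0$ one has the standard expansions (see \cite{FS} for $m=1$)
\begin{equation}\label{g2}
\gamma(s)\to\frac1{4\pi},\qquad g(s)=\frac1{4\pi}\log\frac1s+c_m+o(1),\qquad c_1=\frac{\log8-2}{2\pi}.
\end{equation}
Also,
\begin{equation}\label{g3}
\nabla_xg(s)=-\gamma(s)\Big(\frac{2(x-x')}{|x-x'|^2}-\frac{(0,1)}r\Big).
\end{equation}
Since $g(s)$ is strictly decreasing in $|z-z'|$, every non-zero density gives $\psi_z<0$ for $z>0$. In particular $\{\psi=q\}$ is a null set. Finally, for any $E\subset\Pi$ with $0<\mu(E)<\infty$,
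\begin{equation}\label{g4}
\int_Eg(s)\,d\mu(x')\le C\mu(E)\log\Big(2+\frac{r^{2+3m/2}}{\mu(E)}\Big).
\end{equation}
Indeed, let $\rho=\min\{r/2,(\mu(E)r^{-3m/2})^{1/2}\}$. The disc $B_\rho(x)$ contributes at most $Cr^{3m/2}\rho^2\log(r/\rho)$, and $g\le C\log(r/\rho)$ outside it.

The approximating problems will be posed in the rectangles $D_L=(-L,L)\times(0,L)$. A \emph{truncated solution} is a quadruple $(A,\o,k,L)$, with $\o>0$, $k\ge0$ and $A$ non-empty and symmetric, such that
\begin{equation}\label{trunc}
\psi=\mc G\one_A,\qquad A=\{x\in D_L:\psi>q\},\qquad A\not\supset D_L\cap\{r>L/2\}.
\end{equation}
A solution of \eqref{1.1} is a truncated solution for all large $L$. The dilations
\begin{equation}\label{scale}
(A,\o,k,L)\mapsto(tA,\ t^{m+1}\o,\ t^{2m+2}k,\ tL),\qquad t>0,
\end{equation}
preserve truncated solutions and the ratio $k/\o^2$. Exactly one of them leads to $\o+k=1$, and we then call the truncated solution \emph{normalized}.

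The first lemma says that, far from the axis, $\psi$ exceeds $q$ only by a small fraction.

\begin{lemma}\label{le2.1}
There are constants $r_0$ and $C$ such that every normalized truncated solution with $L\ge2r_0$ satisfies $\Psi\le Cq/\log(2+r)$ in $A$.
\end{lemma}

\begin{proof}
Let $d=|x-x'|$. By \eqref{g1}--\eqref{g3}, if $d\le r/2$ then $|\nabla_xg|\le C/d$ and $g\ge c\log(r/d)$, while if $d\ge r/2$ then $|\nabla_xg|\le Cg/r$. Splitting the integral \eqref{w} at $d=\rho$ gives
\begin{equation}\label{grad}
|\nabla w(x)|\le C\rho\, r^{3m/2}+\frac{C\,w(x)}{\rho\log(r/\rho)}\qquad\hbox{for all }x\in\Pi,\ 0<\rho\le r/2 .
\end{equation}

For $x\in D_L$ now let $\rho=\rho(x)$ be the distance from $x$ to $D_L\setminus A$, and suppose that $0<\rho\le r/4$. There is a point $x_1=(z_1,r_1)$ with $|x-x_1|=\rho$ and $w(x_1)\le Q(r_1)$. Since $|rQ'|\le\frac32Q$, we have $Q(r_1)\le(1+C\rho/r)Q(r)$. At least a quarter of $B_\rho(x)$ lies in $D_L$, and hence in $A$. Its contribution to $w(x_1)$ shows that
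\begin{equation}\label{rho}
\rho^2r^{3m/2}\log(r/\rho)\le CQ(r).
\end{equation}
Integrating \eqref{grad} along the segment from $x_1$ to $x$ and using \eqref{rho}, we get
\begin{equation}\label{wQ}
w(x)\le\Big(1+\frac C{\log(r/\rho)}\Big)Q(r).
\end{equation}

For $r\ge1$ the normalization gives $Q\le r^{1+m/2}$, so \eqref{rho} implies $(\rho/r)^2\le C/r$. Thus, if $r_0$ is large, the continuous function $\rho(x)/r$ omits the value $1/4$ on the connected set $D_L\cap\{r\ge r_0\}$. By the last condition in \eqref{trunc} it vanishes somewhere on this set, so it is less than $1/4$ throughout. Now \eqref{wQ} proves the lemma for $r\ge r_0$.

In particular $v\le C$ on $D_L\cap\{r=r_0\}$. Let $x=(z,y)\in\R^n$ with $|z|<L$ and $|y|<r_0$, and choose $x_1=(z,y_1)$ with $|y_1|=r_0$ and $|x-x_1|\le r_0$. The ball $B_{r_0}(x)$ contributes at most $C$ to $v(x)$. Outside this ball, $N(x-x')\le2^{n-2}N(x_1-x')$. Hence $v(x)\le C$. Since $q\ge cr^{m+1}$ for $r\le r_0$, the proof is complete.
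\end{proof}

For a truncated solution we set
$$
T=\int_A\psi\,d\nu,\qquad J=\int_A\Psi\,d\nu,\qquad P=\int_Ar^{m+1}d\nu,\qquad M=\mu(A),
$$
so that
\begin{equation}\label{T}
T=J+\int_AQ\,d\mu=J+\o P+k\Gamma .
\end{equation}
Up to constant factors, $T$ is the kinetic energy and $P$ is the impulse. The sides of $D_L$ give rise to the non-negative terms
$$
b_1=2L\int_0^L\Psi_+(L,r)\,r^m\,dr,\qquad b_2=L^{m+1}\int_{-L}^L\Psi_+(z,L)\,dz .
$$
The next lemma collects five relations of Pohozaev type.

\begin{lemma}\label{le2.2}
There is a constant $\theta$ such that, with $\Sigma=\{|z|<\theta r\}$, every truncated solution satisfies
\begin{gather}
\big(1+\tfrac m2\big)\o P-\tfrac m2k\Gamma+b_1+b_2=\big(2+\tfrac{3m}2\big)J,\label{Pa}\\
T-2J+2b_1\le\tfrac18T+2\int_{A\cap\Sigma}\psi\,d\nu,\label{Pb}\\
\int_Ar\psi\,d\nu+Lb_2\le\int_Ar\,(6\Psi+2k)\,d\nu .\label{Pc}
\end{gather}
If $k>0$, then also
\begin{equation}\label{Pd}
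\int_Ar^{-1/2}\Psi\,d\nu\le3\o\int_Ar^{m+1/2}\,d\nu+5L^{-1/2}J,
\end{equation}
and, for every $R\in(0,L]$,
\begin{equation}\label{Pe}
\begin{split}
\frac R2\iint_{A\times A}\gamma(s)\Big(\frac1r+\frac1{r'}\Big)d\mu\,d\mu&+\int_A(r-R)Q'\,d\mu\\
&\le\int_A\Big(2+\frac{3m}2\Big(1-\frac Rr\Big)\Big)\phi\,d\mu\le\frac72J .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $X=(X^z,X^r)$ be a $C^1$ vector field on $\Pi$ such that $X$, $\nabla X$ and $X^r/r$ are bounded on $A$. We compute $\int_AX\cdot\nabla\phi\,d\mu=\int_{D_L}X\cdot\nabla\phi_+\,d\mu$ in two ways: by parts, and by inserting \eqref{w}, \eqref{g3} and symmetrizing in $x,x'$. The result is
\begin{equation}\label{master}
\frac12\iint_{A\times A}\gamma(s)\Lambda_X\,d\mu\,d\mu+\int_AX^rQ'\,d\mu+b(X)=\int_A\Big(\operatorname{div}X+\frac{3m}2\frac{X^r}r\Big)\phi\,d\mu .
\end{equation}
Here $b(X)$ is the outward flux of $r^m\Psi_+X$ through $\Pi\cap\p D_L$, and
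$$
\Lambda_X=\frac{2(X(x)-X(x'))\cdot(x-x')}{|x-x'|^2}-\frac{X^r(x)}r-\frac{X^r(x')}{r'} .
$$
We also use two elementary identities. For numbers $\alpha,\alpha'$ and vectors $y,y'$,
\begin{equation}\label{alg}
2(\alpha y-\alpha'y')\cdot(y-y')=(\alpha+\alpha')|y-y'|^2+(\alpha-\alpha')(|y|^2-|y'|^2).
\end{equation}
For an even function $G$ of $Z=z-z'$ and for $h_1\ge h_2\ge0$,
\begin{equation}\label{seg}
\int_{-h_1}^{h_1}\int_{-h_2}^{h_2}\p_Z(ZG)\,dz'\,dz=2\int_{h_1-h_2}^{h_1+h_2}ZG(Z)\,dZ .
\end{equation}

\emph{Proof of \eqref{Pa}, \eqref{Pd} and \eqref{Pe}.} The field $X=x$ has $\Lambda_X=0$ and gives \eqref{Pa}. If $k>0$, then $A$ is at a positive distance from the axis, because $v$ is bounded. The field $X=x-(0,R)$ has $\Lambda_X=R(1/r+1/r')$ and $b(X)\ge0$, and gives \eqref{Pe}. Next take $X=(0,-r\chi)$ with $\chi=r^{-1/2}-L^{-1/2}$. Then $b(X)=0$. Also $\Lambda_X\ge0$ by \eqref{alg}, since $\chi$ is decreasing and non-negative. Moreover,
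$$
X^rQ'\ge-\tfrac32\,\o\, r^{(m+1)/2},\qquad \operatorname{div}X+\tfrac{3m}{2r}X^r\le-\tfrac12r^{-1/2}+\tfrac52L^{-1/2},
$$
and \eqref{Pd} follows.

\emph{Proof of \eqref{Pb}.} For $X=(z,0)$ we have $\gamma\Lambda_X=-Z\p_Zg$. Thus \eqref{master} becomes
$$
T-2J+2b_1=\iint_{A\times A}\p_Z(Zg)\,d\mu\,d\mu .
$$
Write $A=\{|z|<h(r)\}$ and let $\theta\ge1$. Since $\p_Z(Zg)\le g$, the pairs $(x,x')$ with $h(r)\le\theta r$ or $h(r')\le\theta r'$ contribute at most $2\int_{A\cap\Sigma}\psi\,d\nu$.

Now fix $r,r'$ with $h(r)>\theta r$ and $h(r')>\theta r'$. Let $h_1\ge h_2$ be these two half-widths, $\bar r=\max\{r,r'\}$, $G(Z)=g(s)$ and $I=\int_0^{h_1}G$. Then $h_1\ge\theta\bar r$. Since $G$ is decreasing on $(0,\infty)$, we have $ZG(Z)\le I$ for $0<Z\le\bar r$. The quantity $rr'(s+2-2\cos\vartheta)$ lies between $Z^2$ and $Z^2+4\bar r^2$, so \eqref{w} gives $G(Z)\le C(\bar r/Z)^2G(\bar r)$ for $Z\ge\bar r$. Therefore $ZG(Z)\le CI(\bar r/Z)^{1/2}$ for all $Z>0$, and the expression \eqref{seg} is at most
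$$
CIh_2(\bar r/h_1)^{1/2}\le C\theta^{-1/2}h_2I\le C\theta^{-1/2}\int_{-h_1}^{h_1}\int_{-h_2}^{h_2}G\,dz'\,dz .
$$
So the remaining pairs contribute at most $C\theta^{-1/2}T$. We fix $\theta$ so that this is at most $T/8$.

\emph{Proof of \eqref{Pc}.} We work in $\R^n$ with the measure $d\sigma=\sigma\,dx$ from \eqref{v}. For $N=N(x-x')$,
$$
\p_Z(ZN)=\Big((n-2)\frac{|y-y'|^2}{|x-x'|^2}-(n-3)\Big)N .
$$
By \eqref{seg}, this has a non-negative integral over any two symmetric segments. Together with \eqref{alg}, that gives
\begin{align*}
-\int|y|\,y\cdot\nabla_yv\,d\sigma&\ge\frac{n-2}4\iint(|y|+|y'|)\frac{|y-y'|^2}{|x-x'|^2}\,N\,d\sigma\,d\sigma\\
&\ge\frac{n-3}4\iint(|y|+|y'|)\,N\,d\sigma\,d\sigma=\frac{m+1}2\int|y|\,v\,d\sigma .
\end{align*}
Return to the variables $(z,r)$, write $v=r^{-m-1}(\Psi+k)+\o$ on the left, and integrate by parts. We obtain
$$
(2m+3)\int_Ar\Psi\,d\nu+(m+1)k\int_Ar\,d\nu-Lb_2\ge\frac{m+1}2\int_Ar\psi\,d\nu,
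$$
which implies \eqref{Pc}.
\end{proof}

When $k>0$ we put $Q_*=\inf_{r>0}Q(r)$ and define a reference radius by
\begin{equation}\label{R}
R=P/M\ \hbox{ if }m=0,\qquad R=\big(k/(3\o)\big)^{1/2}\ \hbox{ if }m=1 .
\end{equation}
If $m=0$, then $Q_*=k$ and $\int_A(r-R)Q'\,d\mu=0$. If $m=1$, then with $\tau=r/R$,
\begin{equation}\label{Q}
Q=\frac{Q_*}4\big(\tau^{3/2}+3\tau^{-1/2}\big),\qquad (r-R)Q'=\frac{3(\tau-1)(\tau^2-1)}{2\tau(\tau^2+3)}\,Q\ge0 .
\end{equation}
We can now prove the a priori estimates. The index of a sequence is omitted.

\begin{proposition}\label{pr2.1}
Consider a sequence of normalized truncated solutions with $L\to\infty$.
\begin{enumerate}
\item[(a)] If $\o\ge\o_0>0$, then the cores lie in a fixed bounded set.
\item[(b)] If $\o\to0$ and $R\le L$, then
\begin{equation}\label{thin}
T=(1+o(1))Q_*M,\qquad M^2\le CJ,\qquad M=o(Q_*).
\end{equation}
If in addition $m=1$, then $\mu(A\cap\{|r-R|>\eta R\})=o(M)$ for every $\eta>0$.
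\end{enumerate}
\end{proposition}

The conclusions of (b) are invariant under the dilations \eqref{scale}.

\begin{proof}
(a) The constants in this part depend on $\o_0$. By Lemma \ref{le2.1} there is $r_1$ such that $6\Psi+2k\le\psi/2$ in $A\cap\{r\ge r_1\}$. Thus \eqref{Pc} yields
\begin{equation}\label{tight}
\frac12\int_Ar\psi\,d\nu+Lb_2\le6r_1T .
\end{equation}
In particular $b_2\le T/8$ for large $L$. From \eqref{Pa} and $\o P\le T-J$ we get $3J\le T+b_1+b_2$. So the left side of \eqref{Pb} is at least $T/4$, and $\int_{A\cap\Sigma}\psi\,d\nu\ge T/16$. By \eqref{tight}, the region $r>r_2$ contributes at most $T/32$ to this integral, if $r_2$ is a large constant. On the bounded set $A\cap\Sigma\cap\{r\le r_2\}$ we have $\psi\le C$ by Lemma \ref{le2.1}. Hence $T\le C$, and then $P\le C$.

The total mass of $\sigma$ is a constant multiple of $P$. At a point $x=(z,y)\in\R^n$ of the core we have $v(x)>\o_0$. There are fixed radii $\delta<\rho$ such that $B_\delta(x)$ and $\R^n\setminus B_\rho(x)$ each contribute at most $\o_0/4$ to $v(x)$. Therefore $\sigma(B_\rho(x))\ge c$. By symmetry, the same holds for every ball $B_\rho(\tilde z,\tilde y)$ with $|\tilde z|\le|z|$ and $|\tilde y|=|y|$. Only boundedly many of these balls can be disjoint, so $|z|+|y|\le C$.

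(b) Since $\o\to0$ and $k\to1$, we have $\sup_r\o r^{m+1/2}/q(r)\to0$. So \eqref{Pd} gives $\int_Ar^{-1/2}\Psi\,d\nu=o(T)$. Splitting $J$ at $r=\rho$ and using Lemma \ref{le2.1}, we find $J\le\rho^{1/2}o(T)+CT/\log(2+\rho)$ for each fixed $\rho$. Hence
\begin{equation}\label{JT}
J=o(T).
\end{equation}

We claim that $\int_A(Q-Q_*)\,d\mu=o(T)$. If $m=0$, this integral equals $\o P$, which is at most $2J$ by \eqref{Pa}. If $m=1$, then \eqref{Pe}, \eqref{Q} and \eqref{JT} show that
$$
\int_{A\cap\{|r-R|>\eta R\}}Q\,d\mu=o(T)\qquad\hbox{for every }\eta>0,
$$
and the claim follows. By \eqref{T}, the claim gives the first relation in \eqref{thin}. The last display then gives the final assertion of (b).

The claim, \eqref{Pb} and \eqref{JT} imply that eventually $\mu(A\cap\Sigma)\ge M/18$. Let
$$
E=A\cap\Sigma\cap\{r\le40R\}\ \hbox{ if }m=0,\qquad E=A\cap\Sigma\cap\{R/2\le r\le2R\}\ \hbox{ if }m=1 .
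$$
Then $\mu(E)\ge M/40$; for $m=0$ this follows from Chebyshev's inequality. On $E\times E$ we have $R\gamma(s)(1/r+1/r')\ge c$. For $m=1$ this holds because $s$ is bounded, and for $m=0$ because
\begin{equation}\label{pois}
\gamma(s)\Big(\frac1r+\frac1{r'}\Big)=\frac{r+r'}{\pi\big((z-z')^2+(r+r')^2\big)} .
\end{equation}
Hence \eqref{Pe} gives $M^2\le CJ$. Finally $J=o(Q_*M)$, so $M=o(Q_*)$.
\end{proof}

A continuum is a non-empty compact connected set. We need three standard facts. The first is the Leray--Schauder continuation principle \cite{LS,Br}, and the others can be found in \cite[Ch.~I]{Wh}.

\begin{lemma}\label{le2.3}
{\rm(a)} Let $\mc V$ be a non-empty compact convex subset of a Banach space, and let $\Phi:[0,K]\times\mc V\to\mc V$ be continuous. Then $\{(\kappa,v):\Phi(\kappa,v)=v\}$ contains a continuum that meets both $\kappa=0$ and $\kappa=K$.

{\rm(b)} A sequence of continua in a compact metric space has a subsequence that converges to a continuum in the Hausdorff distance.

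{\rm(c)} If $F$ is a proper closed subset of a continuum, then each component of $F$ meets the relative boundary of $F$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th2.1}]
Take a sequence in $\ms S$ with $k\le K$. The dilations that normalize its members have factors bounded away from $0$ and $\infty$. So Proposition \ref{pr2.1}(a) shows that the cores lie in a fixed bounded set. Along a subsequence, $k$ converges, $\one_A$ converges weakly$^*$ to a density $\zeta$, and $v$ converges uniformly. Since $\max v>1/(m+1)$ along the sequence, $\zeta\ne0$. Hence $\{\psi=q\}$ is a null set for the limit, and $\zeta=\one_{\{\psi>q\}}$ almost everywhere. This proves (a). We prove (b) in four steps.

\emph{Step 1: the regularized problems.} Fix $K>0$ and $L\ge2$. Let $\mc V\subset C(\bar D_L)$ be the set of functions $v=r^{-m-1}\mc G\zeta$, where $\zeta$ is a density vanishing outside $D_L$ with $\int\zeta\,r^{m+1}d\nu=1$. This set is convex and compact. By \eqref{v}, its members satisfy $c_L\le v\le C_0$ on $\bar D_L$, where $c_L>0$ and $C_0$ is independent of $L$. Let
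$$
f_\e(t)=\frac{t_+}{\e+t_+},
$$
which is the regularization of \cite{LRZ} with $p=0$. For $v\in\mc V$, $\kappa\in[0,K]$ and $\o\ge0$, define the density
$$
\zeta_\e=f_\e\big(r^{m+1}v-\o(r^{m+1}+\kappa)\big)\,\one_{D_L}.
$$
The integral $\int\zeta_\e r^{m+1}d\nu$ is continuous in $(\kappa,\o,v)$. It is strictly decreasing in $\o$ as long as it is positive, and it vanishes for $\o\ge C_0$. For small $\e$ it exceeds $1$ at $\o=0$, uniformly in $v$. So it equals $1$ for exactly one $\o\in(0,C_0)$, which depends continuously on $(\kappa,v)$.

With this $\o$, the map $\Phi_\e(\kappa,v)=r^{-m-1}\mc G\zeta_\e$ sends $[0,K]\times\mc V$ continuously into $\mc V$. Lemma \ref{le2.3}(a) gives a continuum of fixed points joining $\kappa=0$ to $\kappa=K$. We regard it as a continuum $\ms D_\e$ of triples $(\kappa,\o,v)$ in the compact space $[0,K]\times[0,C_0]\times\mc V$.

\emph{Step 2: the limit $\e\to0$.} By Lemma \ref{le2.3}(b), along a sequence $\e\to0$ the sets $\ms D_\e$ converge to a continuum $\ms D$ joining $\kappa=0$ to $\kappa=K$. Let $(\kappa,\o,v)\in\ms D$, $k=\kappa\o$ and $A=\{x\in D_L:\psi>q\}$. Since $\{\psi=q\}$ is null, the approximating densities converge to $\one_A$ almost everywhere. Hence $\psi=\mc G\one_A$ and $P=1$. The equality $P=1$ gives the last condition in \eqref{trunc}, and it excludes $\o=0$, for which $A=D_L$. Thus $\ms D$ consists of truncated solutions with
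\begin{equation}\label{class}
P=1,\qquad 0<\o\le C_0,\qquad 0\le k\le K\o .
\end{equation}

\emph{Step 3: removal of the truncation.} We claim that, for $K$ fixed and $L$ large, every truncated solution satisfying \eqref{class} has $A\subset D_{L/2}$. Take a sequence of them with $L\to\infty$. Since $\o$ and $k$ are bounded, the factors $t$ that normalize them are bounded below. So $tL\to\infty$, and eventually $R\le L$ whenever $k>0$.

Suppose that $t^{m+1}\o\to0$ along a subsequence. Then \eqref{thin} holds. Since $Q_*\le Q(1)\le(1+K)\o$,
$$
\o=\o P\le T=o(Q_*^2)=o(\o^2),
$$
which contradicts $\o\le C_0$. So Proposition \ref{pr2.1}(a) applies. The sets $tA$, and hence the sets $A$, are uniformly bounded, and the claim follows.

Fix such an $L$. Outside $D_L$ the function $\Psi$ solves the homogeneous equation. It is non-positive on $\p D_L$ and on the axis, and its upper limit at infinity is non-positive. By the maximum principle $\Psi\le0$ outside $D_L$. Thus $\ms D$ consists of solutions of \eqref{1.1}.

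\emph{Step 4: the limit $K\to\infty$.} The dilation to $W=1$ maps $\ms D$ continuously into $\ms S$, and the new flux constant is $\kappa/((m+1)^2\o)$. This vanishes for $\kappa=0$ and is at least $K/(4C_0)$ for $\kappa=K$. So for each integer $j$ there is a continuum $\ms C_j\subset\ms S$ that contains a point $p_j$ with $k=0$ and a point with $k>j$. By (a), we may assume that $p_j\to p\in\ms S$.

Fix $K'>0$. For $j>K'$, the component of $p_j$ in $\ms C_j\cap\{k\le K'\}$ reaches $k=K'$, by Lemma \ref{le2.3}(c). By (a) and Lemma \ref{le2.3}(b), some continuum in $\ms S$ joins $p$ to $k=K'$. Since $K'$ is arbitrary, the component $\ms C$ of $p$ in $\ms S$ satisfies $\mc P_k(\ms C)=[0,\infty)$.
\end{proof}

\section{The shape of the solutions}

\noindent The results of this section hold for all of $\ms S$. In particular they identify the two ends of $\ms C$.

\subsection{The solutions with $k=0$}

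\begin{theorem}\label{th3.1}
Let $(0,\psi)\in\ms S$. If $m=1$, then $\psi$ is Hill's vortex, with core $\Pi\cap\{|x|^2<15/2\}$. If $m=0$, then
$$
A=\{(z,r):\ |z|<z_0,\ 0<r<\eta(z)\},
$$
where $z_0>0$ and $\eta$ is continuous, even, decreasing in $|z|$ and zero at $\pm z_0$. Thus the two patches are in contact along a segment.
\end{theorem}

\begin{proof}
For $m=1$, Amick and Fraenkel \cite{AF86} proved that every non-zero weak solution in $H$ with $k=0$ is a translate of Hill's vortex.

For $m=0$ we use moving planes in $\R^4$, in the spirit of \cite{AF86,Bu}. Here $\sigma=|y|^{-1}\one_{\tilde A}$ with $\tilde A=\{v>1\}$. For $\lambda>0$ let $x^\lambda$ be the reflection of $x$ in the plane $y_1=\lambda$. Then
\begin{equation}\label{mp}
v(x^\lambda)-v(x)=\int_{y_1'>\lambda}\big(N(x-x')-N(x^\lambda-x')\big)\big(\sigma(x'^\lambda)-\sigma(x')\big)\,dx' .
\end{equation}
Call $\lambda$ good if the reflection of $\tilde A\cap\{y_1>\lambda\}$ lies in $\tilde A$. All large $\lambda$ are good. The reflection strictly decreases $|y|$ on $\{y_1>\lambda\}$. So for good $\lambda$ the last factor in \eqref{mp} is non-negative and not almost everywhere zero. Hence $v(x^\lambda)>v(x)$ for $y_1>\lambda$, and $\p_{y_1}v<0$ on $y_1=\lambda$.

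These inequalities imply that nearby values of $\lambda$ are good, since $\tilde A$ is bounded and $v$ is $C^1$ off the axis. A positive limit of good values satisfies $v(x^\lambda)\ge v(x)$ for $y_1>\lambda$, and is therefore good. So every $\lambda>0$ is good, and $v_r<0$ in $\Pi$. By \eqref{v}, $v$ is also strictly decreasing in $|z|$, including on the axis. Since $A=\{v>1\}$ is non-empty and bounded, it has the stated form.
\end{proof}

\subsection{The solutions with large $k$}

\begin{theorem}\label{th3.2}
Consider any sequence in $\ms S$ with $k\to\infty$, and define $a$ by $\pi a^2=|A|$. There are radii $R$, with $a/R\to0$, such that eventually
$$
A=\big\{(0,R)+a\rho\,(\cos\vartheta,\sin\vartheta):\ 0\le\rho<1+\beta(\vartheta)\big\},
$$
where $\beta\to0$ in $C^1(\R/2\pi\mathbb Z)$. Moreover \eqref{1.2} holds.
\end{theorem}

The proof shows that $A$ is almost extremal in an isoperimetric inequality. Playing such an inequality against a Pohozaev identity is an idea of Lions \cite{Li}; see \cite{GPSY} for its use with vortex patches. For a bounded open set $A\subset\R^2$ let
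$$
\mc T(A)=\sup_{0\ne u\in H^1_0(A)}\Big(\int u\Big)^2\Big/\int|\nabla u|^2 .
$$
The quantitative Saint-Venant inequality of \cite{BDV} states that
\begin{equation}\label{SV}
\frac1{8\pi}-\frac{\mc T(A)}{|A|^2}\ge c\,\inf_B\frac{|A\triangle B|^2}{|A|^2},
\end{equation}
where $B$ runs over the discs of area $|A|$.

\begin{proof}[Proof of Theorem \ref{th3.2}]
After normalization we have $\o\to0$. We may take $L$ as large as we like, so $b_1=b_2=0$, Proposition \ref{pr2.1}(b) applies, and $w\le CQ$ in $A$ by Lemma \ref{le2.1}. These facts and the assertions of the theorem are invariant under dilations. So we now dilate to make the radius \eqref{R} equal to $1$, and we put $e=(0,1)$. Note that
\begin{equation}\label{phi}
-\Delta\phi+\frac{3m}{4r^2}\,\phi=r^{3m/2}\one_A,\qquad\hbox{and hence}\qquad\int|\nabla\phi_+|^2\le J .
\end{equation}

\emph{Step 1: $\mu(A\setminus B_\eta(e))=o(M)$ for every $\eta>0$.} Since $\int_\R g_0(s)\,dz=\min\{r,r'\}$, we have
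$$
2h(r)Q_*\le\int_\R w(z,r)\,dz\le rM .
$$
So $h(r)/r\to0$ uniformly. If $m=1$, the assertion now follows from Proposition \ref{pr2.1}(b).

Let $m=0$. By \eqref{phi} and \eqref{SV}, $J\le\mc T(A)\le M^2/(8\pi)$. Put $t=(r+r')/2$. Then \eqref{Pe}, \eqref{pois} and $h(r)=o(r)$ give $\iint_{A\times A}t^{-1}\le(1+o(1))M^2$. On the other hand $\iint_{A\times A}t=M^2$. So the mean of $t+t^{-1}-2\ge0$ over $A\times A$ tends to zero. Considering the pairs with both $r,r'>1+\eta$, or both $r,r'<1-\eta$, we obtain the assertion.

For $m=0$, \eqref{Pa} reads $\o M=2J$, so $cM\le\o\le CM$. Using this, or \eqref{Q} if $m=1$, together with $M=o(Q_*)$, we have in both cases
\begin{equation}\label{Qb}
\begin{gathered}
Q(r)\ge\max\{Q_*,cMr\}\quad\hbox{for all }r>0,\\
Q(r)\le CQ_*\quad\hbox{and}\quad Q'(r)=o(Q_*)\quad\hbox{for }r=1+o(1).
\end{gathered}
\end{equation}

\emph{Step 2: $M\to0$, and $Q_*$ is comparable with $M\log(1/M)$.} On $A$ we have $w>Q_*$. Since $M=o(Q_*)$, \eqref{g4} shows that $r^{2+3m/2}/M\to\infty$ uniformly on $A$. Taking a point of $A$ near $e$, we get $M\to0$ and $Q_*\le CM\log(1/M)$.

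Let $\hat x=(0,\hat r)$ be a maximum point of $\phi$. Then $\phi(\hat x)\ge J/M\ge cM$. Define $\rho$ by $\rho^2\hat r^{3m/2}=\delta M$, where $\delta$ is a small constant, so that $\rho=o(\hat r)$. By \eqref{phi}, $-\Delta\phi_+\le r^{3m/2}$, and the mean value inequality gives
$$
\phi(\hat x)\le\frac{|A\cap B_\rho(\hat x)|}{|B_\rho|}\,\phi(\hat x)+C\delta M .
$$
For small $\delta$, therefore, $A$ fills at least half of $B_\rho(\hat x)$, and $\mu(A\cap B_\rho(\hat x))\ge cM$. By Step 1, $\hat x\to e$. Consequently
$$
cM\log(1/M)\le w(\hat x)\le CQ(\hat r)\le CQ_* .
$$

\emph{Step 3: $A$ shrinks to $e$.} Fix a small $\eta>0$, and suppose that $x\in A$ and $|x-e|\ge2\eta$. The set $A\cap B_\eta(e)$ contributes at most $C_\eta M$ to $w(x)$. The rest of $A$ has measure $o(M)$, and we apply \eqref{g4} to it. With Step 2, this gives
$$
Q(r)<w(x)\le o(Q_*)+o(M)\log(2+r),
$$
which contradicts \eqref{Qb} far enough along the sequence.

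\emph{Step 4: $A$ is close to a disc in measure.} By Step 3 and \eqref{g2}, inequality \eqref{Pe} gives $J\ge(1+o(1))M^2/(8\pi)$. Also $M=(1+o(1))|A|$ and $\int\phi_+=(1+o(1))J$. So \eqref{phi} gives $\mc T(A)\ge(1+o(1))J$. We conclude from \eqref{SV} that
\begin{equation}\label{disc}
J=(1+o(1))\frac{M^2}{8\pi},\qquad|A\triangle B_a(x_1)|=o(a^2)
\end{equation}
for suitable points $x_1\to e$. Since $A$ is even in $z$, we may take $x_1=(0,R)$. From now on $R$ denotes this radius, so that $R\to1$.

\emph{Step 5: convergence in $C^1$.} For $x,x'$ within $o(1)$ of $e$, \eqref{g2} and \eqref{g3} give
$$
\nabla_xg=-\frac1{2\pi}\frac{x-x'}{|x-x'|^2}+\frac{o(1)}{|x-x'|},
$$
while $Q'=o(a^2\log(1/a))=o(a)$. Let $U(\xi)=\frac14(1-|\xi|^2)$ for $|\xi|\le1$ and $U(\xi)=-\frac12\log|\xi|$ for $|\xi|\ge1$. This is the logarithmic potential of the unit disc. By \eqref{disc}, the gradient of $a^{-2}\phi(x_1+a\xi)$ with respect to $\xi$ converges locally uniformly to $\nabla U$. The positivity set of this function converges in measure to the unit disc, which fixes the additive constant. Thus
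\begin{equation}\label{C1}
a^{-2}\phi(x_1+a\xi)\to U(\xi)\qquad\hbox{in }C^1_{\rm loc}(\R^2).
\end{equation}
So, for each fixed $\Lambda>1$, the set $A\cap B_{\Lambda a}(x_1)$ has the form stated in the theorem.

It remains to exclude points $x\in A$ with $d:=|x-x_1|\ge\Lambda a$, where $\Lambda$ is a large constant. By \eqref{g2} and Step 3,
$$
w(x)-w(x_1)=\frac1{2\pi}\int_A\log\frac{|x_1-x'|}{|x-x'|}\,d\mu(x')+O(M).
$$
On $B_a(x_1)$ the integrand is at most $-\log(d/(2a))$. On the rest of $A$, which has measure $o(M)$, it is at most $\log(2d/a)+\log^+(a/|x-x'|)$. Hence
$$
w(x)-w(x_1)\le-cM\log(d/a)+CM .
$$
Since $d\le1$, we have $d\log(1/a)\le1+\log(d/a)$. So \eqref{Qb} gives $|Q(r)-Q(R)|\le o(M)\log(d/a)$. Finally $\phi(x_1)=O(M)$ by \eqref{C1}. Thus $\phi(x)<0$ if $\Lambda$ is large, which contradicts $x\in A$.

\emph{Step 6: the speed.} We now have $P=R^{m+1}\Gamma(1+O(a))$ and $M^2=R^m\Gamma^2(1+O(a))$. If $m=0$, then \eqref{Pa} says that $WP=2J$, and \eqref{1.2} follows from \eqref{disc}.

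If $m=1$, then \eqref{Pa} and \eqref{T} give $2WP=T+6J$. The mean of $-\log|\xi-\xi'|$ over pairs of points of the unit disc is $1/4$. So \eqref{g2} yields
$$
T=\frac{M^2}{2\pi}\Big(\log\frac{8R}a-\frac74+o(1)\Big).
$$
Adding $6J=\frac{M^2}{2\pi}\big(\frac32+o(1)\big)$, we obtain \eqref{1.2}.
\end{proof}

\subsection{The cores of the vortex pairs}

In the plane, the core can neither split nor form a corner while $k>0$. The proof studies the nodal set of a derivative of $\Psi$, as in \cite{CC}, but uses a rotation in place of a translation.

\begin{theorem}\label{th3.3}
Let $m=0$, $(k,\psi)\in\ms S$ and $k>0$. Then $\p A$ is a $C^1$ Jordan curve in $\Pi$ on which $\nabla\Psi\ne0$.
\end{theorem}

\begin{proof}
Here $\Psi=\psi-r-k$ satisfies $-\Delta\Psi=\one_{\{\Psi>0\}}$, and $\nabla\Psi\in C^{3/4}(\bar\Pi)$. Suppose that $\{r:\Psi(0,r)>0\}$ is not an interval. Then $\Psi(0,\cdot)$ has positive local maxima at two points $r_1<r_2$. The function $u=-\Psi_z$ is positive in the quadrant $\Omega=\{z>0,\,r>0\}$ and harmonic in $A$. So $\Psi_{zz}(0,r_i)<0$ by Hopf's lemma. Fix $r_*\in(r_1,r_2)$ and let
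$$
\xi=z\Psi_r-(r-r_*)\Psi_z .
$$
This function has the following properties.
\begin{itemize}
\item It vanishes on $z=0$. In $\Omega$, it is negative near $(0,r_1)$ and positive near $(0,r_2)$.
\item It is negative in $\Omega$ for large $|x|$, because $\psi_r=O(|x|^{-2})$ and $\psi_z=O(z|x|^{-3})$.
\item $\xi(z,0)=z\,(v(z,0)-1)$, where $v(z,0)$ is decreasing for $z>0$.
\end{itemize}

We claim that no bounded component $O$ of $\Omega\cap\{\xi\ne0\}$ has $\xi=0$ on $\p O$. In $\Omega$ the set $\p A$ is a $C^1$ curve. Let $\delta_\Psi$ be arc length on it divided by $|\nabla\Psi|$. Translations and rotations commute with $\Delta$, so $-\Delta u=u\,\delta_\Psi$ and $-\Delta\xi=\xi\,\delta_\Psi$ in $\Omega$. Both functions are continuous and locally in $H^1$. Hence $\operatorname{div}(u^2\nabla(\xi/u))=0$ weakly in $\Omega$.

Let $\chi$ vanish within distance $\e$ of $\p\Omega$, equal $1$ beyond distance $2\e$, and satisfy $|\nabla\chi|\le C/\e$. Testing with $\chi^2(\xi/u)\one_O$ gives
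$$
\int_O\chi^2u^2|\nabla(\xi/u)|^2\le4\int_O\xi^2|\nabla\chi|^2\le C\e^{1/2},
$$
because $\xi\one_O$ is of class $C^{3/4}$ and vanishes on $\p\Omega$. So $\xi/u$ is constant in $O$. This is impossible, since $\xi/u$ vanishes on the non-empty set $\Omega\cap\p O$. The claim is proved.

The component of $\Omega\cap\{\xi>0\}$ adjacent to $(0,r_2)$ is bounded. By the claim, its boundary contains a point $(z_1,0)$ with $\xi(z_1,0)>0$. Join $(0,r_2)$ to $(z_1,0)$ by a simple arc within this component. The arc cuts off a bounded part of $\Omega$, on whose boundary $\xi\ge0$. This part contains the component of $\Omega\cap\{\xi<0\}$ adjacent to $(0,r_1)$, which contradicts the claim.

So $\{r:\Psi(0,r)>0\}$ is an interval $(r_-,r_+)$, and $r_->0$ because $k>0$. In each of the regions $0<r<r_-$ and $r>r_+$, the function $\Psi$ is harmonic, non-positive and not identically zero. Hopf's lemma gives $\Psi_r(0,r_\pm)\ne0$. At all other points of $\p A$ we have $\Psi_z\ne0$. Since $A$ is symmetric, the theorem follows.
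\end{proof}

\section{Final comments}

\noindent Theorems \ref{th2.1}, \ref{th3.1} and \ref{th3.2} establish the connections seen in the computations of Norbury and Pierrehumbert. The computations suggest more, namely that $\ms C$ is a smooth curve and that every core is convex. We have not proved this, nor that there is only one solution for each $k$. Local uniqueness results for rings near the two ends are given in \cite{AF88} and \cite{CLQZZ}; they were not used above. We also make no claim about the particular curve constructed in \cite{GH}, or about the angle at which the Sadovskii patches meet the axis.

For rings, we know that the core is connected when $k=0$ and when $k$ is large. We have not excluded that, for some intermediate values of $k$, a member of $\ms C$ consists of several coaxial rings. The proof of Theorem \ref{th3.3} does not apply to rings, because for $m=1$ the equation is not invariant under rotations of the $(z,r)$-plane.

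\begin{thebibliography}{99}

\bibitem{AS} A. Ambrosetti and M. Struwe, Existence of steady vortex rings in an ideal fluid, \emph{Arch. Rational Mech. Anal.} 108 (1989), 97--109.

\bibitem{AF86} C. J. Amick and L. E. Fraenkel, The uniqueness of Hill's spherical vortex, \emph{Arch. Rational Mech. Anal.} 92 (1986), 91--119.

\bibitem{AF88} C. J. Amick and L. E. Fraenkel, The uniqueness of a family of steady vortex rings, \emph{Arch. Rational Mech. Anal.} 100 (1988), 207--241.

\bibitem{AT} C. J. Amick and R. E. L. Turner, A global branch of steady vortex rings, \emph{J. Reine Angew. Math.} 384 (1988), 1--23.

\bibitem{BDV} L. Brasco, G. De Philippis and B. Velichkov, Faber--Krahn inequalities in sharp quantitative form, \emph{Duke Math. J.} 164 (2015), 1777--1831.

\bibitem{Br} F. E. Browder, On continuity of fixed points under deformations of continuous mappings, \emph{Summa Brasil. Math.} 4 (1960), 183--191.

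\bibitem{Bu} G. R. Burton, Uniqueness for the circular vortex-pair in a uniform flow, \emph{Proc. Roy. Soc. London A} 452 (1996), 2343--2350.

\bibitem{CC} X. Cabr\'e and S. Chanillo, Stable solutions of semilinear elliptic problems in convex domains, \emph{Selecta Math.} 4 (1998), 1--10.

\bibitem{CLQZZ} D. Cao, S. Lai, G. Qin, W. Zhan and C. Zou, Uniqueness and stability of steady vortex rings for 3D incompressible Euler equation, arXiv:2206.10165.

\bibitem{CJS} K. Choi, I.-J. Jeong and Y.-J. Sim, On existence of Sadovskii vortex patch: a touching pair of symmetric counter-rotating uniform vortices, \emph{Ann. PDE} 11 (2025).

\bibitem{FS} H. Feng and V. \v Sver\'ak, On the Cauchy problem for axi-symmetric vortex rings, \emph{Arch. Ration. Mech. Anal.} 215 (2015), 89--123.

\bibitem{Fr} L. E. Fraenkel, On steady vortex rings of small cross-section in an ideal fluid, \emph{Proc. Roy. Soc. London A} 316 (1970), 29--62.

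\bibitem{FB} L. E. Fraenkel and M. S. Berger, A global theory of steady vortex rings in an ideal fluid, \emph{Acta Math.} 132 (1974), 13--51.

\bibitem{FT} A. Friedman and B. Turkington, Vortex rings: existence and asymptotic estimates, \emph{Trans. Amer. Math. Soc.} 268 (1981), 1--37.

\bibitem{GH} C. Garc\'ia and S. V. Haziot, Global bifurcation for corotating and counter-rotating vortex pairs, \emph{Comm. Math. Phys.} 402 (2023), 1167--1204.

\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi and Y. Yao, Symmetry in stationary and uniformly rotating solutions of active scalar equations, \emph{Duke Math. J.} 170 (2021), 2957--3038.

\bibitem{HM} T. Hmidi and J. Mateu, Existence of corotating and counter-rotating vortex pairs for active scalar equations, \emph{Comm. Math. Phys.} 350 (2017), 699--747.

\bibitem{HT} D. Huang and J. Tong, Steady contiguous vortex-patch dipole solutions of the 2D incompressible Euler equation, \emph{Arch. Ration. Mech. Anal.} 249 (2025).

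\bibitem{LS} J. Leray and J. Schauder, Topologie et \'equations fonctionnelles, \emph{Ann. Sci. \'Ecole Norm. Sup.} 51 (1934), 45--78.

\bibitem{Li} P.-L. Lions, Two geometrical properties of solutions of semilinear problems, \emph{Applicable Anal.} 12 (1981), 267--272.

\bibitem{LRZ} J. L\'opez-G\'omez, P. H. Rabinowitz and F. Zanolin, Non-negative solutions of a sublinear elliptic problem, arXiv:2403.04396.

\bibitem{Ni} W.-M. Ni, On the existence of global vortex rings, \emph{J. Analyse Math.} 37 (1980), 208--247.

\bibitem{No72} J. Norbury, A steady vortex ring close to Hill's spherical vortex, \emph{Proc. Cambridge Philos. Soc.} 72 (1972), 253--284.

\bibitem{No73} J. Norbury, A family of steady vortex rings, \emph{J. Fluid Mech.} 57 (1973), 417--431.

\bibitem{Pi} R. T. Pierrehumbert, A family of steady, translating vortex pairs with distributed vorticity, \emph{J. Fluid Mech.} 99 (1980), 129--144.

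\bibitem{Sa} V. S. Sadovskii, Vortex regions in a potential stream with a jump of Bernoulli's constant at the boundary, \emph{J. Appl. Math. Mech.} 35 (1971), 729--735.

\bibitem{ST} P. G. Saffman and S. Tanveer, The touching pair of equal and opposite uniform vortices, \emph{Phys. Fluids} 25 (1982), 1929--1930.

\bibitem{Wh} G. T. Whyburn, \emph{Topological Analysis}, Princeton University Press, 1958.

\end{thebibliography}

\end{document}
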